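\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\discr}{discr}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title[A decomposition theorem for Lagrangian fibrations]{A decomposition theorem for Lagrangian fibrations of symplectic varieties}
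\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lagrangian fibration of a projective, possibly singular, symplectic variety is birational to a finite quotient of a product of fibrations of four kinds: fibrations of abelian varieties, elliptic K3 surfaces, fibrations with Zariski dense monodromy, and exceptional fibrations. The exceptional fibrations are isotrivial of dimension $4$, $6$ or $8$, and their monodromy is one of the complex reflection groups $G_4$, $G_5$, $G_8$, $G_{25}$, $G_{32}$. This describes isotrivial fibrations of all the types introduced by Kim, Laza and Martin, with no assumption on sections or multiple fibers. We show that all five groups occur, that exceptional fibrations can have moduli, and that they are bounded up to isogeny and twist. As an application, every Lagrangian fibration of a $\QQ$-factorial terminal irreducible symplectic variety of Picard rank two and dimension at least $10$ has Zariski dense monodromy. This fails in dimension $8$.
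\end{abstract}

\maketitle

\section{Introduction}

Irreducible symplectic varieties are one of the three kinds of factors in the Beauville--Bogomolov decomposition of singular varieties with trivial canonical class \cite{HP}. Lagrangian fibrations provide the main route to their classification. Every hyper-K\"ahler manifold with $b_2\ge 5$ deforms to one fibered over $\PP^n$ \cite{OAI,EM}, and fibered primitive symplectic varieties of a given dimension form finitely many deformation classes \cite{EFGMS}. The basic invariant of a Lagrangian fibration $\pi:X\to B$ with smooth fiber $F$ is its monodromy group $G\subset \GL(H^1(F,\ZZ))$. In the typical examples $G$ is Zariski dense in $\Sp_{2n}$, where $2n=\dim X$. In this article we determine the structure of $\pi$ when it is not.

The extreme case is that of finite $G$, or equivalently of isotrivial $\pi$. For hyper-K\"ahler manifolds it was studied by Kim, Laza and Martin \cite{KLM}. They proved that $F$ is isogenous to a power of an elliptic curve, and they sorted isotrivial fibrations into types A.1, A.2 and B by the Kodaira dimensions of the covers that kill $G$. They classified the fibrations of type A with a rational section and left the remaining types open. For non-isotrivial fibrations of primitive symplectic varieties, Bakker \cite{Bak} proved that the fibers have maximal variation, extending \cite{vGV}. Varvak \cite{Var} then showed that the derived Mumford--Tate group of the very general fiber is $\Sp_{2h}^k$ with $hk=n$. These last results describe the fibers, and our aim is to describe the total space.

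Two sources of small monodromy are evident: finite quotients of abelian varieties and finite quotients of products. There turns out to be exactly one more. To define it, call a prime divisor $D\subset B$ \emph{removable} if near a general point of $D$ the fibration is birational to a cyclic quotient of a smooth Lagrangian fibration, and \emph{essential} otherwise (Definition~\ref{def:removable}). On an elliptic K3 surface the removable singular fibers are those of types $\mathrm{I}_0^*$, $\mathrm{II}^*$, $\mathrm{III}^*$ and $\mathrm{IV}^*$. We use the Shephard--Todd names for complex reflection groups.

\begin{definition}\label{def:exceptional}
An \emph{exceptional fibration} is an isotrivial Lagrangian fibration of an irreducible symplectic variety whose monodromy group is generated by the local monodromies around essential divisors, and acts on the tangent space of $F$ as one of
\[ G_4,\ G_5,\ G_8\quad (n=2),\qquad G_{25}\quad (n=3),\qquad G_{32}\quad (n=4). \]
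\end{definition}

Our main result is the following.

\begin{theorem}\label{main:decomposition}
Every Lagrangian fibration of a projective symplectic variety is birational to a finite quotient of a product of Lagrangian fibrations $\pi_i:X_i\to B_i$, each of which is one of the following:
\begin{enumerate}
\item a fibration of an abelian variety;
\item an elliptic K3 surface;
\item a fibration of an irreducible symplectic variety of dimension $2d\ge4$ whose monodromy is Zariski dense in $\Sp_{2d}$;
\item an exceptional fibration.
\end{enumerate}
\end{theorem}

The theorem concerns $X$ itself: no isogeny or Tate--Shafarevich twist is needed. In the isotrivial case one can read off the factors from the general singular fibers.

\begin{theorem}\label{main:isotrivial}
Let $\pi$ be an isotrivial Lagrangian fibration of a primitive symplectic variety of dimension $2n$. Let $N\subset G$ be the normal subgroup generated by the local monodromies around essential divisors.
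\begin{enumerate}
\item If $N$ is trivial, then $\pi$ is birational to a finite quotient of a fibration of an abelian variety.
\item If $N$ is abelian and nontrivial, then $\pi$ is birational to a finite quotient of $S^n\to(\PP^1)^n$, where $S$ is an isotrivial elliptic K3 surface with a fiber of type $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$.
\item If $N$ is not abelian, then $\pi$ is birational to a finite quotient of a power of an exceptional fibration. It is not birational to a finite quotient of any product of elliptic K3 surfaces and fibrations of abelian varieties.
\end{enumerate}
\end{theorem}

Case (1) is type A.1 of \cite{KLM}, so types A.2 and B are described by cases (2) and (3). Case (3) has no counterpart for K3 surfaces. Our next result shows that it occurs, and that the list of groups in Definition~\ref{def:exceptional} cannot be shortened. Write $\Sigma\subset B$ for the union of the prime divisors with nontrivial local monodromy.

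\begin{theorem}\label{main:exceptional}\leavevmode
\begin{enumerate}
\item Each of the groups $G_4,G_5,G_8,G_{25},G_{32}$ is the monodromy group of an exceptional fibration over $\PP^n$ for which $\Sigma$ is a reflection arrangement.
\item Let $C\subset\PP^4$ be a tricanonically embedded curve of genus two. There is an exceptional fibration over the dual space, with monodromy $G_{32}$, for which $\Sigma$ is the union of the dual hypersurface $C^\vee$ and a hyperplane.
\item The pairs $(B,\Sigma)$ arising from exceptional fibrations form a bounded family. Each pair arises from only finitely many exceptional fibrations, up to isogeny and twist of the generic fiber.
\end{enumerate}
\end{theorem}

Since $C^\vee$ determines $C$, the examples in (2) have three moduli.

We give two applications. The first concerns varieties with simply connected smooth locus, for which the finite group in Theorem~\ref{main:decomposition} is very restricted.

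\begin{theorem}\label{main:simplyconnected}
Let $\pi$ be a Lagrangian fibration of a primitive symplectic $2n$-fold $X$ with $X_\reg$ simply connected. If $G$ is not Zariski dense in $\Sp_{2n}$, then $\pi$ is birational to one of the following:
\begin{enumerate}
\item the quotient of a fibration of an abelian variety by a finite group that acts on the tangent space of the fiber as a complex reflection group;
\item a finite quotient of the $n$-th power of an elliptic K3 surface $S$; for $n\ge3$ the group can be taken to be $\ker(H^n\to H)\rtimes\mathfrak S_n$, where $H$ is a finite abelian group of symplectic automorphisms of $S$;
\item a finite quotient of a single exceptional fibration, in which case $n\le4$.
\end{enumerate}
\end{theorem}

The varieties in (2) go back to Fujiki \cite{Fuj}. The theorem shows that $\Sp_{2h}^k$ with $h,k\ge2$ does not occur when $X_\reg$ is simply connected, which answers a question in \cite[\S2.3]{Var}.

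The second application concerns general fibrations. On a hyper-K\"ahler manifold with $b_2\ge7$, a very general deformation of $\pi$ is not isotrivial \cite{KLM} and has Hodge generic fibers \cite{Var}. The total space of a very general polarized deformation has Picard rank two. We treat this situation for singular varieties, with no condition on $b_2$.

\begin{theorem}\label{main:general}
Let $X$ be a $\QQ$-factorial terminal irreducible symplectic variety of Picard rank two. If $\dim X\ge10$, then every Lagrangian fibration of $X$ has Zariski dense monodromy. There is such a variety of dimension $8$, with $b_2=4$, that has an isotrivial Lagrangian fibration over $\PP^4$.
\end{theorem}

\begin{remark}
We do not classify the factors with dense monodromy. Nor do we list all exceptional fibrations, or decide which finite quotients of them have smooth models. The theorem of Varvak is used only for non-isotrivial factors, so Theorems~\ref{main:isotrivial} and~\ref{main:exceptional} do not depend on it.
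\end{remark}

Here is an outline of the argument. The Beauville--Bogomolov decomposition says nothing about an irreducible $X$, but it is not a birational invariant. For example, a Kummer surface reveals its abelian surface only after sixteen curves are contracted. In \S\ref{sec:fibers} we single out one distinguished component over each removable divisor, and in \S\ref{sec:contracted} we contract all the others. On the resulting model, a cover of the base that reduces the monodromy and is branched only over removable divisors induces a quasi-\'etale cover of the total space. The decomposition theorem, applied to this model, therefore produces factors whose monodromy is generated by its connected part and by essential local monodromies.

The key local fact is that an essential local monodromy never has order $2$. Hence it cannot permute the summands of $H^1(F)$, and in the isotrivial case it is a reflection of order $3$, $4$ or $6$. Very few irreducible groups are generated by such reflections, and this gives the list in \S\ref{sec:factors}. In \S\ref{sec:exceptional} we construct exceptional fibrations from the flat metrics of Couwenberg--Heckman--Looijenga \cite{CHL} and from curves on K3 surfaces. The applications are proved in \S\ref{sec:applications}.

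\subsection*{Notation and Conventions}
We work over $\CC$. A \emph{symplectic variety} is a normal projective variety $X$ with a symplectic form $\sigma$ on $X_\reg$ that extends holomorphically to a resolution. It has canonical singularities and $K_X\sim0$. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties that is \'etale in codimension one. We call $X$ \emph{primitive} if $H^1(X,\mathcal O_X)=0$ and $\sigma$ spans the reflexive $2$-forms. We call $X$ \emph{irreducible} if $\sigma$ generates the algebra of reflexive forms on every quasi-\'etale cover.

A \emph{Lagrangian fibration} is a surjective morphism $\pi:X\to B$ with connected fibers onto a normal projective variety, whose general fiber $F$ is a Lagrangian abelian variety contained in $X_\reg$. It is equidimensional \cite[Thm.~18]{Sch}. Two fibrations are \emph{birational} if there is a birational map of total spaces that preserves the symplectic forms and covers an isomorphism of the bases. A \emph{finite quotient} of $\pi$ is a fibration $X/\Gamma\to B/\Gamma$, where $\Gamma$ is a finite group of automorphisms of $X$ preserving $\sigma$ and the fibration.

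If $\pi$ is isotrivial, then $G$ is a finite group of automorphisms of the abelian variety $F$. We write $V$ for its representation on the tangent space of $F$, so that $H^1(F,\CC)\cong V\oplus\overline V$. A \emph{reflection} is a linear map of finite order whose fixed space is a hyperplane, called its \emph{mirror}. Theorem numbers in \cite{CHL} and \cite{Sch} refer to the arXiv versions.

\section{General singular fibers}\label{sec:fibers}

In this section we study a Lagrangian fibration $\pi:X\to B$ over the general point of a prime divisor $D\subset B$. Multiple fibers are allowed. We write $B_0\subset B_\reg$ for a dense open set over which $\pi$ is smooth, $T_D\in G$ for the local monodromy around $D$ (defined up to conjugation), and $m_D$ for its order.

By a \emph{divisor over $X$} we mean a prime divisor $W$ on a normal birational model, identified with its valuation. Put $a(W)=\ord_W(\sigma^n)\ge0$, and call $W$ \emph{crepant} if $a(W)=0$. All prime divisors on $X$ are crepant. The prime divisors on a $\QQ$-factorial terminalization of $X$, which exists by \cite{BCHM}, are exactly the crepant divisors. If $g:X'\dashrightarrow X$ is dominant and generically finite, and $W'$ lies over $W$ with ramification index $r$, then
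\begin{equation}\label{eq:hurwitz}
\ord_{W'}(g^*\sigma^n)+1=r\,(a(W)+1).
\end{equation}

\subsection{Local monodromy}
The following bound is known for smooth total spaces; see \cite{HO} and \cite[\S3]{Var}. We include a proof in our setting.

\begin{lemma}\label{lem:rank}
We have $\rk(T_D-1)\le2$ on $H^1(F,\QQ)$.
\end{lemma}
\begin{proof}
We may assume $n\ge2$. Let $\tilde X\to X$ be a log resolution of the preimage of $D$, and let $b\in D$ be general. Near $b$ the preimage of $D$ is a normal crossing divisor $\sum\mu_iW_i$ whose strata are smooth over $D$. Put $Z_i=W_i\cap\tilde X_b$ and $Z=\bigcup Z_i$. For a K\"ahler form $\kappa$ on $\tilde X$,
\[ 0=\int_F\sigma\bar\sigma\kappa^{n-2}=\sum_i\mu_i\int_{Z_i}\sigma\bar\sigma\kappa^{n-2}. \]
The integrands are nonnegative, so $\sigma$ vanishes on each $Z_i$.

Given $v\in T_bD$, lift $v$ locally to $W_i$ and contract with $\sigma$. This gives a holomorphic $1$-form $\alpha_i(v)$ on $Z_i$ that does not depend on the lift. Choosing lifts tangent to $W_i\cap W_j$ shows that $\alpha_i(v)$ and $\alpha_j(v)$ agree on $Z_i\cap Z_j$. We obtain a linear map from $T_bD$ to the $(1,0)$-part of $\mathrm{Gr}^W_1H^1(Z)$. It is injective. Indeed, if $W_i$ is the strict transform of a divisor on $X$, then at a general point of $Z_i$ the form $\sigma$ is nondegenerate and $Z_i$ is Lagrangian, so $\alpha_i(v)\ne0$ for $v\neq0$. Hence $b_1(Z)\ge2n-2$.

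Let $\Delta$ be a small disc through $b$ transverse to $D$, with coordinate $z$. The space $H^1(Z)=H^1(\tilde X_\Delta)$ injects into $H^1(\tilde X_{\Delta^*})$. The kernel of $H^1(\tilde X_{\Delta^*})\to H^1(F)$ is spanned by $dz/z$, which has nonzero residues. Thus $H^1(Z)$ injects into the $T_D$-invariants of $H^1(F)$.
\end{proof}

\subsection{Removable and essential divisors}
Assume that $m_D$ is finite. Choose a finite Galois cover $\tilde B\to B$ over which $\pi$ has a rational section, and whose ramification index over $D$ is divisible by $m_D$. Let $R$ be the local ring of a prime divisor $\tilde D$ over $D$. By the N\'eron--Ogg--Shafarevich criterion, the generic fiber of $X\times_B\tilde B$ extends to an abelian scheme $\cA$ over $R$. The valuation of its special fiber $\cA_0$ restricts to a divisor $E_D$ over $X$, which we call the \emph{central divisor}. It does not depend on the choices, because abelian schemes are preserved by base change and isomorphisms between their generic fibers extend. Put
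\[ \mu_D=\ord_{E_D}(\pi^*D),\qquad \beta_D=\frac{a(E_D)+1}{\mu_D}. \]

\begin{definition}\label{def:removable}
The divisor $D$ is \emph{removable} if $m_D$ is finite and $E_D$ is crepant. Otherwise it is \emph{essential}.
\end{definition}

This depends only on the birational class of $\pi$. For an elliptic K3 surface, $\mu_D=m_D$ and $\beta_D$ is the log canonical threshold of the fiber. The essential fibers with finite monodromy are then those of types II, III and IV, with $\beta_D=\frac56,\frac34,\frac23$. The same distinction appears in \cite[\S4]{KLM} and, for Coulomb branches, in \cite{Cec}.

\begin{proposition}\label{prop:local}
Assume that $m_D$ is finite.
\begin{enumerate}
\item $m_D$ divides $\mu_D$, and $\beta_D\le1$.
\item If $m_D\le2$, then $D$ is removable.
\end{enumerate}
\end{proposition}
\begin{proof}
The inertia group $I$ of $\tilde D$ is cyclic and acts on $\cA$. Its action on $H^1(\cA_0)$ has image $\langle T_D\rangle$. Dividing by the subgroup that fixes $\cA_0$ pointwise changes neither the special fiber nor the regularity of the total space. We may thus assume that $I$ acts faithfully on $\cA_0$. Then $\cA\to Q=\cA/I$ is \'etale in codimension one. The scheme $Q$ is a proper model of $X$ over $R^I$, which is unramified over the local ring of $D$, and its reduced special fiber is $E_D$. Hence $\mu_D=|I|$, a multiple of $m_D$.

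Let $W$ be a prime divisor on $X$ dominating $D$, and regard it as a divisor over $Q$. The divisor of $\sigma^n$ on $Q$ is $a(E_D)E_D$. Therefore
\begin{equation}\label{eq:discr}
0=a(W)=\discr(W,Q)+a(E_D)\ord_W(E_D),\qquad \ord_W(E_D)\ge1/\mu_D,
\end{equation}
where $\discr$ denotes the discrepancy. The pair $(Q,E_D)$ is log canonical, being a quotient of $(\cA,\cA_0)$. So $\discr(W,Q)\ge\ord_W(E_D)-1$, and \eqref{eq:discr} gives $\beta_D\le1$.

Now let $m_D\le2$. The stabilizer of a geometric point of $\cA_0$ contains no nontrivial translation, so it embeds in $\langle T_D\rangle$ and has order at most $2$. The quotient of a smooth variety by an involution that is free in codimension one has canonical singularities. Thus $\discr(W,Q)\ge0$, and \eqref{eq:discr} forces $a(E_D)=0$.
\end{proof}

Essential divisors survive in all symplectic covers.

\begin{lemma}\label{lem:covers}
Let $\pi':X'\to B'$ be another Lagrangian fibration. Let $g:X'\dashrightarrow X$ be a dominant rational map that preserves the symplectic forms and covers a finite morphism $B'\to B$.
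\begin{enumerate}
\item If $m_D$ is finite, then the divisors over $X'$ lying over $E_D$ are exactly the $E_{D'}$, where $D'\subset B'$ runs through the prime divisors over $D$.
\item If $D$ is essential, then so is every prime divisor $D'$ over $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
On general fibers $g$ is an isogeny followed by a translation. So it identifies their rational cohomology, and $T_{D'}$ is a positive power of $T_D$. This proves (2) when $m_D=\infty$.

Otherwise, choose $\tilde B$ dominating $B'$ so that $\pi'$ has a rational section over $\tilde B$. Over each $\tilde D$ the map $g$ extends to an isogeny $\cA'\to\cA$. The Galois group permutes the extensions of $E_D$ to $X\times_B\tilde B$ transitively, so they are the special fibers $\cA_0$ for the various $\tilde D$. The only divisor over $\cA_0$ is $\cA_0'$. This proves (1). Finally, \eqref{eq:hurwitz} gives $a(E_{D'})\ge a(E_D)$, which proves (2).
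\end{proof}

Suppose that $\pi$ is isotrivial. By Lemma~\ref{lem:rank}, $T_D$ acts on $V$ trivially or as a reflection of order $2$, $3$, $4$ or $6$. By Proposition~\ref{prop:local}, the order is at least $3$ when $D$ is essential. We call the mirrors of these reflections and of their conjugates the \emph{essential mirrors}. In the situation of Lemma~\ref{lem:covers}, every loop around $D$ has a power that lifts to a loop around some $D'$. We conclude:

\begin{corollary}\label{cor:mirrors}
If $\pi$ is isotrivial, then every essential mirror of $\pi$ is an essential mirror of $\pi'$.\qed
\end{corollary}

We will use two elementary facts about reflections in a finite group. Two of them commute exactly when their mirrors are equal or orthogonal. Whether the group generated by a set of them is irreducible depends only on the set of mirrors.

\section{Contracted models and their covers}\label{sec:contracted}

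We now construct the birational model to which the Beauville--Bogomolov decomposition will be applied. We then check that the decomposition is compatible with the fibration.

\subsection{The contracted model}

\begin{definition}
A Lagrangian fibration $\pi:X\to B$ is \emph{contracted} if, for every removable divisor $D$, the only prime divisor on $X$ dominating $D$ is $E_D$.
\end{definition}

\begin{proposition}\label{prop:model}
Every Lagrangian fibration is birational to a contracted one.
\end{proposition}
\begin{proof}
Replace $X$ by a $\QQ$-factorial terminalization. Then $E_D$ is a divisor on $X$ for every removable $D$. Let $\Theta$ be the sum of all other prime divisors on $X$ that dominate a removable divisor. This is a finite sum, supported over $B\setminus B_0$. It is \emph{very exceptional} over $B$: it is vertical, and every prime divisor on $B$ is dominated by a prime divisor on $X$ that is not in $\Theta$.

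For small rational $\epsilon>0$ the pair $(X,\epsilon\Theta)$ is klt, and $K_X+\epsilon\Theta\sim_\QQ\epsilon\Theta$. By \cite[Thm.~1.8]{Bir}, a minimal model program with scaling over $B$ for such a pair terminates and contracts $\Theta$. The result $\bar X\to B$ agrees with $X$ over $B_0$. Every prime divisor on $\bar X$ is crepant, so $\bar X$ is a symplectic variety, and its fibration is contracted.
\end{proof}

Let $X'\to X$ be a quasi-\'etale cover. It is \'etale over $X_\reg$ by purity. Hence the Stein factorization of $X'\to B$ is a Lagrangian fibration $\pi':X'\to B'$, whose monodromy group has finite index in $G$.

\begin{proposition}\label{prop:unfold}
Let $\pi:X\to B$ be contracted.
\begin{enumerate}
\item For every quasi-\'etale cover, $\pi'$ is contracted. A prime divisor on $B'$ is removable if and only if its image in $B$ is.
\item Let $G'\subset G$ be a normal subgroup of finite index that contains $T_D$ for every essential $D$. Then $X$ has a quasi-\'etale cover with monodromy group $G'$.
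\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $D'$ lie over $D$. If $D'$ is removable, then so is $D$ by Lemma~\ref{lem:covers}. If $D$ is removable, then any prime divisor on $X'$ dominating $D'$ lies over $E_D$. It equals $E_{D'}$ by the same lemma, and in particular $E_{D'}$ is crepant.

(2) Let $B'\to B$ be the normal cover with Galois group $G/G'$. Let $X'$ be the normalization of $X$ in the function field of $X\times_BB'$. The map $X'\to X$ is \'etale over $B_0$. By equidimensionality, it remains to consider prime divisors on $X$ that dominate a prime divisor $D\subset B$. The ramification index of $B'$ over $D$ is the order $e$ of $T_D$ in $G/G'$. If $D$ is essential, then $e=1$. If $D$ is removable, the divisor in question is $E_D$, and $e$ divides $\mu_D$ by Proposition~\ref{prop:local}. So $X'\to X$ is unramified over $E_D$ by Abhyankar's lemma.
\end{proof}

\subsection{Product covers}
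A \emph{product cover} of a symplectic variety $X$ is a quasi-\'etale cover
\[ P=X_0\times X_1\times\dots\times X_k\longrightarrow X, \]
where $X_0$ is an abelian variety, possibly a point, and the other factors are irreducible symplectic. By the K\"unneth formula the symplectic form on $P$ is a sum $\sum\sigma_i$ of symplectic forms on the factors. Product covers exist by the decomposition theorem \cite[Thm.~1.5]{HP}; Calabi--Yau factors of dimension at least three cannot occur, since they carry no $1$-forms or $2$-forms. The next lemma is standard in substance. Splitting a fibration along a product cover is also behind the irreducibility criterion of \cite{LLX}.

\begin{lemma}\label{lem:product}
Let $P\to X$ be a product cover.
\begin{enumerate}
\item Every Lagrangian fibration of $P$ is a product of Lagrangian fibrations of the $X_i$. If it is contracted, so are the factors.
\item After replacing each $X_i$ by a quasi-\'etale cover, $P\to X$ is Galois. Its Galois group acts by products of isomorphisms between the factors.
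\end{enumerate}
\end{lemma}
\begin{proof}
(1) The fibration is the contraction defined by a semiample line bundle. Since $H^1(X_i,\mathcal O)=0$ for $i\ge1$, this bundle is an exterior product of semiample bundles. So the fibration is a product of contractions $X_i\to B_i$. Their general fibers are isotropic, hence Lagrangian by a dimension count. The central divisor of $D\times\prod_{j\ne i}B_j$ is $E_D\times\prod_{j\neq i}X_j$, which gives the last claim.

(2) Quasi-\'etale covers of $X$ correspond to subgroups of finite index in $\Pi=\pi_1(X_\reg)$. The cover $P$ corresponds to $\prod\Pi_i$, where $\Pi_i=\pi_1(X_{i,\reg})$. Let its Galois closure $\hat P$ correspond to $K\subset\prod\Pi_i$, and put $K_i=K\cap\Pi_i$. Then $\prod K_i$ defines a product cover $P'$ dominating $\hat P$. The varieties $P$ and $P'$ have the same reflexive forms, and hence so does $\hat P$.

The foliations $\cF_i$ on $\hat P$ induced by the factors can be recovered from these forms. The common kernel of the $1$-forms is $\bigoplus_{i\ge1}\cF_i$, and $\cF_0$ is its $\sigma$-orthogonal. The $2$-forms whose kernel contains $\cF_0$ are the combinations of $\sigma_1,\dots,\sigma_k$. Among the nonzero ones, the multiples of the $\sigma_i$ are those whose kernel is maximal under inclusion, and $\cF_i$ is the $\sigma$-orthogonal of $\ker\sigma_i$. So the Galois group of $\hat P\to X$ permutes the $\cF_i$.

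The group $K_i$ is normal in $K$, and it is the image of the fundamental group of a general leaf of $\cF_i$ over $X_\reg$. Hence conjugation by $\Pi$ permutes the $K_i$, and $P'\to X$ is Galois. By the same argument its Galois group permutes the foliations on $P'$, which proves the last claim.
\end{proof}

\section{Classification of the factors}\label{sec:factors}

In this section we prove Theorems~\ref{main:decomposition} and~\ref{main:isotrivial}. We need two known facts about a Lagrangian fibration of a primitive symplectic variety. The first is
\begin{equation}\label{eq:rankone}
\dim\big(\wedge^2H^1(F,\QQ)\big)^G=1.
\end{equation}
It goes back to Voisin and Matsushita. For singular varieties it follows from the invariant cycle theorem and the computation of the restriction map in \cite{FSY}; see also \cite{Bak}. In the isotrivial case it implies that $V$ is irreducible, as in \cite{KLM}.

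For the second, let $\mathbf G^\circ$ be the identity component of the complex Zariski closure of $G$. If $\pi$ is not isotrivial, the derived Mumford--Tate group of the very general fiber is $\Sp_{2h}^k$, acting through the sum of the standard representations \cite[Cor.~4.11]{Var}. The group $\mathbf G^\circ$ is a normal subgroup of it \cite{And}. So there is an orthogonal decomposition with $l\ge1$,
\begin{equation}\label{eq:varvak}
H^1(F,\CC)=H_0\oplus H_1\oplus\dots\oplus H_l,\qquad \mathbf G^\circ=\Sp(H_1)\times\dots\times\Sp(H_l),
\end{equation}
where $\dim H_i=2h$ for $i\ge1$.

\begin{lemma}\label{lem:groups}
Let $G\subset\GL(V)$ be a finite irreducible group that preserves a full lattice and is generated by reflections of order at least $3$. If $\dim V\ge2$, then $G$ is $G_4$, $G_5$, $G_8$, $G_{25}$ or $G_{32}$.
\end{lemma}
\begin{proof}
The representation $V\oplus\overline V$ is defined over $\QQ$, so the character field of $V$ has degree at most two. It contains a root of unity of order at least $3$, so it is $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$. We use the Shephard--Todd classification \cite{ST,LT}. In an imprimitive group the reflections of order at least $3$ are diagonal, so they do not generate an irreducible group. The primitive groups with field $\QQ(\sqrt{-1})$ are $G_8,G_{29},G_{31}$. Those with field $\QQ(\sqrt{-3})$ are $G_4,G_5,G_{25},G_{26},G_{32},G_{33},G_{34}$. All reflections in $G_{29},G_{31},G_{33},G_{34}$ have order $2$, and the reflections of order $3$ in $G_{26}$ generate $G_{25}$.
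\end{proof}

Put $G^\circ=G\cap\mathbf G^\circ$. The index $[G:G^\circ]$ is finite and cannot increase in a quasi-\'etale cover. We say that the monodromy is \emph{minimal} if this index is the same for all quasi-\'etale covers. Every fibration has a quasi-\'etale cover with minimal monodromy, and minimality is inherited by further covers.

\begin{proposition}\label{prop:factors}
Let $\pi:X\to B$ be a contracted Lagrangian fibration of an irreducible symplectic variety, with minimal monodromy.
\begin{enumerate}
\item If $\pi$ is not isotrivial, then $G$ is Zariski dense in $\Sp_{2n}$.
\item If $\pi$ is isotrivial and $n\ge2$, then $\pi$ is exceptional.
\item If $\pi$ is isotrivial and $n=1$, then the minimal resolution of $X$ is a K3 surface with a fiber of type $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G'$ be generated by $G^\circ$ and all conjugates of the essential local monodromies. By Proposition~\ref{prop:unfold}(2), it is the monodromy group of a quasi-\'etale cover. Minimality gives $G'=G$.

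(1) In \eqref{eq:varvak}, the group $G$ preserves $H_0$ and permutes $H_1,\dots,H_l$. Suppose that $T_D$ permutes $r\ge2$ of them cyclically. Its fixed space in their sum is isomorphic to the fixed space of $T_D^r$ in one of them. So it has codimension at least $2h(r-1)$, with equality only if $T_D^r$ is the identity on the sum. By Lemma~\ref{lem:rank} we must have $h=1$ and $r=2$, equality must hold, and $T_D$ must act trivially on the other summands. Thus $T_D^2=1$, and $D$ is removable by Proposition~\ref{prop:local}.

It follows that $G=G'$ preserves every $H_i$. Each nonzero summand then carries an invariant symplectic form, so \eqref{eq:rankone} gives $H_0=0$ and $l=1$.

(2) The group $G=G'$ is generated by essential local monodromies, which are reflections of order at least $3$. It is irreducible by \eqref{eq:rankone}, so Lemma~\ref{lem:groups} applies.

(3) Since $X$ has no $1$-forms, its minimal resolution is a K3 surface and $G\ne1$. As $G=G'$, there is an essential fiber.
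\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:decomposition}]
By Proposition~\ref{prop:model} we may assume that $\pi$ is contracted. Take a product cover $P=\prod X_i\to X$. By Proposition~\ref{prop:unfold}(1) and Lemma~\ref{lem:product}(1), its fibration is a product of contracted fibrations $X_i\to B_i$. Replace the factors by quasi-\'etale covers with minimal monodromy. Then replace them by further covers so that $P\to X$ is Galois, with group $\Gamma$.

The group $\Gamma$ acts on the Stein factorization $\prod B_i$ of $P\to B$, with quotient $B$. So $\pi$ is the quotient of the product fibration by $\Gamma$. The factors with $i\ge1$ are described by Proposition~\ref{prop:factors}. Finally, replace those of dimension two by their minimal resolutions. The action of $\Gamma$ lifts, because it is given by products of isomorphisms between the factors.
\end{proof}

\begin{remark}\label{rem:transitive}
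The sum of the forms $\sigma_i$ over a $\Gamma$-orbit of factors is $\Gamma$-invariant. If $X$ is primitive, there is therefore only one orbit of factors of positive dimension. In this case $P$ is either an abelian variety or a power of a single fibered factor, and $\Gamma$ permutes the copies transitively.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main:isotrivial}]
By Remark~\ref{rem:transitive} and Proposition~\ref{prop:factors}, the variety $P$ constructed above is of one of three forms. It is an abelian variety, or a power of a K3 surface as in (2), or a power of an exceptional fibration. By Proposition~\ref{prop:unfold}(1) and Corollary~\ref{cor:mirrors}, it has the same essential mirrors as $\pi$. In the first case there are none. In the second there are exactly $n$, and they are pairwise orthogonal. In the third, two of them are distinct and not orthogonal. So $N$ is respectively trivial, abelian and nontrivial, or nonabelian.

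For the last assertion, an isotrivial product of elliptic K3 surfaces and fibrations of abelian varieties has abelian monodromy. If $\pi$ is birational to a finite quotient of it, then $N$ is abelian by Corollary~\ref{cor:mirrors}.
\end{proof}

\section{Exceptional fibrations}\label{sec:exceptional}

This section proves Theorem~\ref{main:exceptional}. We first explain how to build an isotrivial fibration from a flat structure on its base, and how to recognize that it is exceptional.

\subsection{From flat structures to fibrations}
Let $B$ be a smooth projective $n$-fold and $B_0\subset B$ a dense open set. Let $U\to B_0$ be a connected \'etale Galois cover whose group $G$ acts faithfully on an abelian $n$-fold $F$, fixing the origin. Suppose that we are given a $G$-invariant form
\[ \sigma=\sum_{j=1}^n dx_j\wedge\theta_j\quad\text{on } F\times U, \]
where the $x_j$ are linear coordinates on $F$. We assume that the $1$-forms $\theta_j$ extend holomorphically to a smooth compactification of $U$, and that $\det\theta=\theta_1\wedge\dots\wedge\theta_n$ has no zeros on $U$.

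Let $D\subset B\setminus B_0$ be a prime divisor, given by $z=0$ in coordinates $(z,s_2,\dots,s_n)$ at a general point. Up to a unit,
\begin{equation}\label{eq:beta}
\det\theta=z^{\beta_D-1}\,dz\wedge ds_2\wedge\dots\wedge ds_n
\end{equation}
for a rational number $\beta_D>0$. Since $\sigma^n$ is a constant multiple of $dx_1\wedge\dots\wedge dx_n\wedge\det\theta$, this agrees with the definition of $\beta_D$ in \S\ref{sec:fibers}.

\begin{proposition}\label{prop:construction}
Assume that for every such $D$ the inertia group is generated by a reflection, of order $m_D$, and that $\beta_D\le1$. Then $(F\times U)/G\to B_0$ extends to a Lagrangian fibration $X\to B$ of a $\QQ$-factorial terminal symplectic variety. The divisor $D$ is removable if and only if $\beta_D=1/m_D$.
\end{proposition}
\begin{proof}
Write $m=m_D$, $z=t^m$ and $k=m\beta_D$, so that $1\le k\le m$. Near the zero section, in suitable coordinates, a generator of the inertia group acts by $(x_1,t)\mapsto(\zeta^jx_1,\zeta t)$ and fixes the other coordinates. Here $\zeta$ is a primitive $m$-th root of unity and $0<j<m$. Up to a unit, $\sigma^n=t^{k-1}dx\wedge dt\wedge ds$. Its invariance gives $j+k=m$.

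Consider the exceptional divisor of the blowup of $x_1=t=0$ with weights $(j,1)$. The form $\sigma^n$ vanishes along it to order $j+k-1=m-1$, and the inertia group fixes it pointwise. By \eqref{eq:hurwitz}, $\sigma^n$ does not vanish along its image in the quotient.

Take a smooth projective compactification of $(F\times U)/G$ over $B$ on which all these images appear, and remove the zero divisor of $\sigma^n$. We get a symplectic manifold whose image contains all codimension one points of $B$, and whose form extends to a smooth compactification. By Sacc\`a's compactification theorem \cite[Thm.~1]{Sac}, these two properties give the required $X\to B$. The last claim holds because $a(E_D)=k-1$.
\end{proof}

\begin{lemma}\label{lem:recognition}
Let $\pi:X\to B$ be an isotrivial Lagrangian fibration with $n\ge2$. If $G$ is irreducible on $V$ and generated by essential local monodromies, then $\pi$ is exceptional.
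\end{lemma}
\begin{proof}
By Lemma~\ref{lem:groups} it suffices to show that $X$ is irreducible symplectic. By Corollary~\ref{cor:mirrors}, the monodromy of a product cover of $X$ is still irreducible. So by Lemma~\ref{lem:product}(1) this cover has a single factor, which is not an abelian variety. Thus $X$ has an irreducible symplectic quasi-\'etale cover $P$. Every quasi-\'etale cover of $X$ is dominated by one of $P$, so $X$ is irreducible symplectic.
\end{proof}

\subsection{Reflection arrangements}\label{sec:arrangements}
Let $W\subset\GL_{n+1}(\CC)$ be one of the reflection groups in Table~\ref{table:arrangements}. Each has $m(n+1)$ mirrors, and all its reflections have order $m-1$. Let $B_0\subset\PP^n$ be the complement of the mirrors.

\begin{table}[h]
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$W$ & $G(3,3,3)$ & $B_3$ & $G_{25}$ & $D_4$ & $A_5$\\\hline
$n$ & 2 & 2 & 2 & 3 & 4\\\hline
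$m$ & 3 & 3 & 4 & 3 & 3\\\hline
Number of mirrors & 9 & 9 & 12 & 12 & 15\\\hline\hline
Monodromy group $G$ & $G_4$ & $G_5$ & $G_8$ & $G_{25}$ & $G_{32}$\\\hline
\end{tabular}
\medskip
\caption{Exceptional fibrations degenerating along the mirrors of $W$.}
\label{table:arrangements}
\end{table}

We use the following result of Couwenberg, Heckman and Looijenga \cite[\S3 and Thm.~5.13]{CHL}; see also \cite{dBP} for the existence of the metric. \emph{There is a $W$-invariant flat K\"ahler metric on $B_0$ with cone angle $2\pi(1-1/m)$ along every mirror. Its affine holonomy group $\Omega$ is crystallographic, and its developing map induces a finite morphism of projective varieties $\PP^n\to\CC^n/\Omega$.} In their terminology, this is the Dunkl system with all weights equal to $1/m$. The number of mirrors makes it parabolic, and the reflections of order $m-1$ give the Schwarz condition in codimension one.

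\begin{proof}[Proof of Theorem~\ref{main:exceptional}(1)]
Write $\CC^n/\Omega=A/G$, where $A$ is the quotient of $\CC^n$ by the translations in $\Omega$ and $G$ is the linear holonomy group. Since $\PP^n$ surjects onto $A/G$, the space $H^{1,1}(A)^G$ is one-dimensional. So $G$ is irreducible.

Let $U\to B_0$ be the $G$-cover. The developing map gives an equivariant \'etale morphism $U\to A$. Let $F$ be the complex conjugate of $A$, with the linear action of $G$. The tangent spaces of $F$ and $A$ are dual representations, so $F\times A$ carries an invariant symplectic form $\sum dx_j\wedge dy_j$. We pull it back to $F\times U$. Along a mirror the flat coordinates are $(z^{1-1/m},s_2,\dots,s_n)$. So the local monodromy is a reflection of order $m$, and $\beta_D=1-1/m\ne1/m$. These local monodromies generate $G$, because $\PP^n$ is simply connected. Proposition~\ref{prop:construction} and Lemma~\ref{lem:recognition} now give an exceptional fibration over $\PP^n$.

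The pair $(n,m)$ determines $G$, except in the first two columns, where $G$ is $G_4$ or $G_5$. By $W$-invariance, the linear holonomy extends to the braid group of $W$. The standard generators map to reflections $s_i$ with eigenvalue $e^{2\pi\sqrt{-1}/m}$. They generate $G$, since the loops around the mirrors map to the conjugates of $s_i^{m-1}=s_i^{-1}$.

For $W=G(3,3,3)$ the $s_i$ are conjugate. The abelianization of $G_5$ is $(\ZZ/3)^2$, so $G=G_4$. For $W=B_3$ we have $(s_1s_2)^2=(s_2s_1)^2$ and $s_1s_3=s_3s_1$. Any two reflections in $G_4$ with the same eigenvalue satisfy $ss's=s'ss'$. If $G$ were $G_4$, these relations would force $s_1=s_2=s_3$, which is absurd. So $G=G_5$.
\end{proof}

\subsection{Curves of genus two}
The next construction is a relative Prym variety for curves on a K3 surface, in the spirit of \cite{MT}. Its periods are the hypergeometric integrals of \cite{DM}.

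\begin{proof}[Proof of Theorem~\ref{main:exceptional}(2)]
Write $C$ as $u^2=f(x)$, where $f$ is a sextic with distinct roots. Let $S$ be the K3 double plane $u^2+y^6=f(x)$, with $2$-form $\omega=du\wedge dx/y^5$. The polynomials $g(x)=\sum_{j=0}^3g_jx^j$ parametrize the hyperplane sections $u=g$ of $C$. They form the complement of a hyperplane $H_\infty$ in $\PP^4=|3K_C|$. The curve $S\cap\{u=g\}$ is the plane sextic
\[ C_g:\quad y^6=f(x)-g(x)^2. \]
It is smooth exactly for $g$ in $B_0=\PP^4\setminus(C^\vee\cup H_\infty)$. The hypersurface $C^\vee$ is irreducible of degree $2\cdot6+2=14$.

Let $F_g\subset\mathrm{Jac}(C_g)$ be the part on which $y\mapsto e^{2\pi\sqrt{-1}/6}y$ acts by primitive sixth roots of unity. Its holomorphic $1$-forms are spanned by $\eta_j=x^jdx/y^5$ for $0\le j\le3$. They all lie in one eigenspace, so the Hodge decomposition is flat. Hence the family $F_g$ is isotrivial, and it has the form $(F\times U)/G$ with $G$ its monodromy group.

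The pullback of $\omega$ to the family of curves is $\sum dg_j\wedge\eta_j$. Write $\eta_j=\sum_ic_{ij}\,dx_i$ in a flat orthonormal basis over $U$, and put $\theta_i=\sum_jc_{ij}\,dg_j$. Then $\sum dx_i\wedge\theta_i$ is $G$-invariant, and $\det\theta$ has no zeros on $U$. The fiber integral of $\omega\wedge\bar\omega$ is a constant multiple of $\sum\theta_i\wedge\bar\theta_i$. Since $\omega$ is holomorphic on a compactification of the family, the $\theta_i$ are square integrable on a smooth compactification of $U$. They therefore extend holomorphically.

We compute the local monodromies by the Picard--Lefschetz formula for hypergeometric integrals. At a general point of $C^\vee$, two roots of $f-g^2$ collide. The monodromy is a reflection, and the period over the vanishing cycle behaves like
\[ \int_{-\sqrt z}^{\sqrt z}(x^2-z)^{-5/6}dx=c\,z^{-1/3}. \]
At a general point of $H_\infty$ we have $g=g^0/z$ for a general cubic $g^0$, and
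\[ \eta_j=z^{5/3}\,x^j\big(z^2f-(g^0)^2\big)^{-5/6}dx. \]
The roots form three pairs, each at distance of order $z$. Before multiplying by $z^{5/3}$, the periods over the three vanishing cycles have the monodromy of $z^{-2/3}$, and those over a complementary cycle are single valued. After multiplying, the first three are single valued and the last has the monodromy of $z^{5/3}$.

So along both divisors the monodromy is a reflection of order $3$, and $\beta\in\frac23+\ZZ$. As $\beta>0$, we have $\beta\ge\frac23$. A power of $\det\theta$ is a rational pluricanonical form on $\PP^4$, so
\[ 14(1-\beta_{C^\vee})+(1-\beta_{H_\infty})=5. \]
This forces $\beta_{C^\vee}=\beta_{H_\infty}=\frac23$. Proposition~\ref{prop:construction} gives a Lagrangian fibration over $\PP^4$ for which both divisors are essential.

The group $\pi_1(B_0)$ is generated by the loops around $C^\vee$, which are all conjugate. So $G$ is generated by one conjugacy class of reflections, and $V$ is the sum of $V^G$ and one irreducible representation. If $V^G$ were nonzero, a nonzero combination of the $\theta_i$ would descend to a holomorphic $1$-form on $\PP^4$. Thus $V$ is irreducible. By Lemma~\ref{lem:recognition} the fibration is exceptional, and $G=G_{32}$ because $n=4$.
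\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Theorem~\ref{main:exceptional}(3)]
Let $\pi:X\to B$ be exceptional. Choose a Galois cover $\tilde B\to B$ that trivializes the general fibers. The pullback of $\sigma$ to $F\times\tilde B$ is the sum of a form $\sum dx_j\wedge\theta_j$ and a $2$-form from $\tilde B$. By the K\"unneth formula the $\theta_j$ are holomorphic on every smooth model of $\tilde B$. The form $\sigma^n$ is a constant multiple of $dx_1\wedge\dots\wedge dx_n\wedge\det\theta$. So the Galois group acts on $\det\theta$ by a character, and a power of $\det\theta$ descends to a rational pluricanonical form on $B$. By \eqref{eq:hurwitz}, formula \eqref{eq:beta} holds along every prime divisor $D$. Therefore
\[ K_B+\Delta\sim_\QQ0,\qquad \Delta=\sum_D(1-\beta_D)D. \]
This is the canonical bundle formula for $\pi$; compare \cite[\S4]{KLM}.

The divisor $\Delta$ is effective by Proposition~\ref{prop:local}. The pair $(B,\Delta)$ is klt, because $\det\theta$ is holomorphic on all smooth models of $\tilde B$. Comparing monodromies shows that $\beta_D$ has denominator $m_D$. So $\Delta$ has support $\Sigma\neq\emptyset$ and coefficients in $\frac1{12}\ZZ$. The base $B$ is $\QQ$-factorial of Picard rank one, by \cite[Thm.~3]{Sch} applied to a terminalization of $X$. Hence $\Delta$ is big. By \cite[Thm.~1.3]{HX}, klt log Calabi--Yau pairs of fixed dimension, with big boundary and coefficients in a fixed finite set of rational numbers, form a bounded family.

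Finally, $\pi_1(B_\reg\setminus\Sigma)$ is finitely generated, so it has finitely many homomorphisms to the five groups. The resulting representation $V$ determines the rational variation of Hodge structure. So it determines the generic fiber up to isogeny and twist.
\end{proof}

\section{Applications}\label{sec:applications}

We finish by proving Theorems~\ref{main:simplyconnected} and~\ref{main:general}.

\subsection{Simply connected smooth locus}

\begin{proof}[Proof of Theorem~\ref{main:simplyconnected}]
Let $X$ be birational to $P/\Gamma$ as in Remark~\ref{rem:transitive}, with smooth K3 factors. Since $X$ has no nontrivial quasi-\'etale cover, $\Gamma$ is generated by the inertia groups of the divisors $W'$ over $P$ that lie over prime divisors on $X$. Such an inertia group fixes the center $Z\subset P$ of $W'$ pointwise. The restriction of $\sigma$ to a prime divisor on $X$ has generic rank $2n-2$, and so has its pullback to $W'$. This pullback comes from a $2$-form on a resolution of $Z$, by the functorial pullback of reflexive forms \cite{Keb}. Hence $\dim Z\ge2n-2$. A nontrivial symplectic automorphism of finite order fixes no divisor pointwise. So $\Gamma$ is generated by elements whose fixed locus has codimension two.

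If $P$ is an abelian variety, then $\Gamma$ acts on its tangent space as $V\oplus V^\vee$. The generators then act on $V$ as reflections, which gives (1). Suppose next that $P$ is a power of a factor of dimension $2d\ge4$. An element that permutes the factors nontrivially has fixed locus of codimension at least $2d$. By transitivity there is only one factor. It is exceptional because $G$ is not dense, which gives (3).

It remains to treat $P=S^n$ with $n\ge3$. Each generator either acts on a single factor or is a twisted transposition $(p_i,p_j)\mapsto(h^{-1}p_j,hp_i)$. The image of $\Gamma$ in $\mathfrak S_n$ is transitive and generated by transpositions, so it is all of $\mathfrak S_n$. By conjugation, every transposition lifts to a twisted transposition in $\Gamma$. We use lifts of the transpositions $(1\,j)$ to identify the factors, so that $\mathfrak S_n\subset\Gamma$.

Let $K$ be the group of elements of $\Gamma$ that act only on the first factor. Then $K^n$ is normal in $\Gamma$. Replacing $S$ by the minimal resolution of $S/K$ and $\Gamma$ by $\Gamma/K^n$, we may assume $K=1$. Now $\Gamma$ is generated by $\mathfrak S_n$ and by elements $(h,h^{-1},1,\dots,1)$. Let $H$ be the group generated by these $h$. The commutator of $(h,h^{-1},1,\dots)$ and $(h',1,h'^{-1},\dots)$ lies in $K$. So $H$ is abelian and $\Gamma=\ker(H^n\to H)\rtimes\mathfrak S_n$.
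\end{proof}

\begin{remark}
If $X$ is a manifold and $n\ge4$, then $H=1$ in case (2), so that $\pi$ is birational to $S^{[n]}\to\PP^n$. Indeed, $S^n/\Gamma$ then has a symplectic resolution \cite[\S6]{GLR}. If $H\ne1$, some $p\in S$ has a cyclic stabilizer of order $m\ge2$. The stabilizer of $(p,\dots,p)$ is $G(m,m,n)$, and its quotient singularity has no symplectic resolution \cite{Bel}. In particular this describes all fibrations of types A.2 and B on manifolds of dimension at least $10$.
\end{remark}

\subsection{Picard rank two}

\begin{proof}[Proof of Theorem~\ref{main:general}]
Let $\pi:X\to B$ be a Lagrangian fibration. As $X$ has Picard rank two, every vertical divisor is numerically a pullback from $B$. So it has degree zero on all curves in fibers. Suppose that two prime divisors $W_1\neq W_2$ dominate the same divisor $D$. The fiber over a general point of $D$ is connected, meets $W_1$ and is not contained in $W_1$. It thus contains a curve of positive degree on $W_1$, a contradiction. Since $X$ is terminal, $E_D$ is a divisor on $X$ for every removable $D$. Hence $\pi$ is contracted. Apply Proposition~\ref{prop:factors} to a quasi-\'etale cover with minimal monodromy. For $n\ge5$ only the first case is possible, so $G$ is dense.

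For the example we take $W=A_5$ and $G=G_{32}$ in \S\ref{sec:arrangements}. We are free to choose any $G$-invariant lattice for $F$. We take the lattice $\Lambda$ spanned by the roots, which is $E_8$ with its structure of module over $\mathcal E=\ZZ[e^{2\pi\sqrt{-1}/3}]$. Let $X\to\PP^4$ be the $\QQ$-factorial terminal model of Proposition~\ref{prop:construction}. It is irreducible symplectic by Lemma~\ref{lem:recognition}. Its Picard rank is at least $2$, so it suffices to prove $b_2(X)\le4$.

First we show that the preimage of each mirror $D$ is irreducible. Let $s\in G$ be a reflection with root $\alpha$. For an adjacent root $\alpha'$, the vector $(1-s)\alpha'$ is a unit multiple of $\alpha$. So $(1-s)\Lambda=\mathcal E\alpha=\Lambda\cap\CC\alpha$, which means that the fixed locus of $s$ in $F$ is connected. In the proof of Proposition~\ref{prop:construction} we have $(m,k,j)=(3,2,1)$. Blowing up the fixed locus and taking the quotient gives a smooth model over the general point of $D$. It has two components over $D$, with $a=1$ and $a=0$. So there is only one crepant divisor over $D$.

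Put $X^\circ=(F\times U)/G$, and let $\ell$ be the pullback of the hyperplane class. The group $H^2(X,\QQ)$ injects into the cohomology of a resolution. There, a class that vanishes on $X^\circ$ is the sum of a multiple of $\ell$ and an exceptional divisor. The latter is zero by the negativity lemma. Hence $b_2(X)\le1+\dim W_2H^2(X^\circ)$, where
\[ W_2H^2(X^\circ)=H^2(F)^G\oplus\big(H^1(F)\otimes W_1H^1(U)\big)^G\oplus W_2H^2(B_0). \]
The first summand has dimension one by \eqref{eq:rankone}. The third vanishes because $B_0$ is a complement of hyperplanes. The second is the sum of $M=(V\otimes W_1H^1(U))^G$ and its conjugate. It remains to show that $\dim M\le1$.

The space $M$ lies in $H^1(\pi_1(B_0),V)$, and $\pi_1(B_0)$ is a quotient of the pure braid group on six strands. Let $A_{ij}$ be its standard generators. A cocycle representing a class in $M$ defines an affine action on $V$ in which $A_{ij}^3$ acts trivially. So $A_{ij}$ acts as an affine reflection with prescribed linear part, and it is determined by one number, the position of its mirror.

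For $1<j<k$, the linear parts of $A_{1j},A_{1k},A_{jk}$ have three distinct mirrors and generate a copy of $G_4$. The full twist on these three strands commutes with all three generators. Its linear part is $-1$ on the plane $V/V^{G_4}$, so it has a unique fixed point there. This point lies on the three affine mirrors. Thus the mirror of $A_{jk}$ is determined by those of $A_{1j}$ and $A_{1k}$. The space of such cocycles therefore has dimension at most $5$. It contains the $4$-dimensional space of coboundaries, so $\dim M\le1$.
\end{proof}

\end{document}
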